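\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Mapping tori and local quasiconvexity]{Mapping tori are the only obstruction to local quasiconvexity in cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cubulated hyperbolic group with a distorted finitely generated subgroup has a quasiconvex subgroup $N\rtimes\Z$, where $N$ is a non-abelian free group of finite rank or a closed surface group. In particular, random groups at positive density less than $1/6$ contain hyperbolic groups $F_n\rtimes\Z$.

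\medskip
\noindent\textbf{2020 Mathematics Subject Classification: 20F67, 20J05}\\
\emph{Key words and phrases:} hyperbolic group, quasiconvexity, mapping torus, Cannon--Thurston map, $L^2$-Betti number
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated subgroup $H$ of a hyperbolic group $G$ is \emph{quasiconvex} when its inclusion is a quasi-isometric embedding, and is \emph{distorted} otherwise. The group $G$ is \emph{locally quasiconvex} when none of its finitely generated subgroups is distorted. If $H$ is itself hyperbolic, a continuous extension $\partial H\to\partial G$ of the inclusion is called a \emph{Cannon--Thurston map}. For quasiconvex $H$ this map exists and is injective.

The basic distorted subgroups are fibers. By a \emph{mapping torus} we will always mean a group $N\rtimes\Z$ whose \emph{fiber} $N$ is a non-abelian free group of finite rank or the fundamental group of a closed hyperbolic surface. In a hyperbolic mapping torus the fiber is distorted, and yet it has a Cannon--Thurston map. This is due to Cannon and Thurston \cite{CT} for surfaces and to Mitra \cite{Mitra} in general. In the fundamental group of a closed hyperbolic $3$-manifold nothing else happens: every distorted finitely generated subgroup is virtually a fiber \cite{AgolTame,CG,Canary}.

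Two well-known questions, both recorded in \cite{MitraSurvey}, ask how much of this picture survives in other hyperbolic groups. Mitra asked whether Cannon--Thurston maps always exist, and Baker and Riley \cite{BR} found a $C'(1/6)$ group in which they do not. Swarup asked whether a distorted finitely presented subgroup $H$ must, like a fiber, have \emph{infinite height}: whether for all $n$ there are distinct cosets $g_1H,\dots,g_nH$ with $\bigcap g_iHg_i^{-1}$ infinite. It is also known that finitely generated subgroups can fail to be finitely presented \cite{Rips}, and that free subgroups can be far more distorted than any fiber \cite{BDR,DR}.

So an individual distorted subgroup need not resemble a fiber. We show that nevertheless there is no distortion without a fiber somewhere, provided $G$ is \emph{cubulated}, that is, acts properly and cocompactly on a CAT$(0)$ cube complex. All $C'(1/6)$ groups are cubulated \cite{Wise}, including those of Rips and of Baker and Riley.

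\begin{thm}\label{main}
If $G$ is a cubulated hyperbolic group, then exactly one of the following holds.
\begin{enumerate}
\item[(a)] $G$ is locally quasiconvex and virtually free-by-cyclic.
\item[(b)] $G$ has a quasiconvex subgroup $N\rtimes\Z$, where $N$ is a non-abelian free group of finite rank or the fundamental group of a closed hyperbolic surface.
\end{enumerate}
\end{thm}

In a \emph{free-by-cyclic} group we allow the free kernel to have infinite rank.

One consequence is that Swarup's question has a positive answer in cubulated groups when it is asked of all subgroups at once.

\begin{cor}\label{equivalent}
For a cubulated hyperbolic group $G$ the following are equivalent.
\begin{enumerate}
\item[(i)] $G$ is locally quasiconvex.
\item[(ii)] All finite-rank free subgroups and all closed surface subgroups are quasiconvex.
\item[(iii)] Every finitely presented subgroup has finite height.
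\item[(iv)] Every hyperbolic subgroup has an injective Cannon--Thurston map.
\end{enumerate}
\end{cor}

Another is that mapping tori, and with them non-injective Cannon--Thurston maps, occur in generic groups.

\begin{cor}\label{random}
A non-elementary cubulated hyperbolic group contains a quasiconvex mapping torus if it has non-negative Euler characteristic, or has virtual cohomological dimension at least $3$, or has a finitely generated subgroup that is not finitely presented.

In particular, with probability tending to $1$, a random group on $k\ge2$ generators contains a quasiconvex subgroup $F_n\rtimes\Z$ with $2\le n<\infty$. This holds at every density $0<d<1/6$, and for every fixed number $m\ge k-1$ of relators.
\end{cor}

The closest earlier result is that of Linton \cite{Linton}, who proved the dichotomy for free-by-cyclic groups. Write $b_n$ for the $n$th $L^2$-Betti number. By Kielak and Linton \cite{KL}, Linton's result covers the cubulated hyperbolic groups of dimension two with $b_2=0$. Fisher, Linton and S\'anchez-Peralta \cite{FLS} recently showed that those of dimension two with $b_2>0$ have finitely generated subgroups that are not finitely presented. Such subgroups are distorted, but their existence does not by itself provide a distorted \emph{hyperbolic} subgroup.

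The main difficulty is the case $b_2>0$. All the $L^2$-Betti numbers of a mapping torus vanish, so we need a subgroup whose generators and relations balance exactly. We can lower $b_2$ by splitting $G$ as a graph of groups, passing to a cover, and deleting edges. But deleting an edge removes many relations at once, and could jump over the balance point. We express $b_2$ as the maximum of a modular function (Proposition~\ref{minmax}), and then study an infinite cyclic cover of a graph whose $b_2$ is positive and as small as possible (Proposition~\ref{descent}). This shows that the balance point cannot always be missed.

\section{Proof of the theorem}

Call a group \emph{admissible} when it is hyperbolic, bi-orderable, and virtually the fundamental group of a compact special cube complex. A hyperbolic fundamental group of a compact special cube complex is admissible, since it embeds in a right-angled Artin group \cite{HW} and these are bi-orderable \cite{DT}. Quasiconvex subgroups of an admissible group are admissible and separable \cite{HW}, and all its subgroups are virtually RFRS \cite{AgolRFRS}. We need the last property only in order to quote (1) below.

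Call a group \emph{thin} when it is admissible, locally quasiconvex and virtually free-by-cyclic. Finitely generated subgroups of thin groups are thin, and so are free groups of finite rank. We will use the following known results.

\begin{thm}\label{known}
\leavevmode
\begin{enumerate}
\item \textup{(Fisher \cite[Theorem A]{Fisher}, extending \cite[Theorem 1.1]{KL}.)} A finitely generated virtually RFRS group $K$ is virtually free-by-cyclic if and only if $\cd_\Q K\le2$ and $b_2(K)=0$.
\item \textup{(Feighn--Handel \cite{FH}.)} If $K=F\rtimes\langle t\rangle$ is finitely generated and $F$ is free, then $K$ is an HNN-extension of a finite-rank subgroup $B=F(X)*F(Y)$ of $F$, with stable letter $t$ and defining homomorphism $F(X)\to B$, $x\mapsto txt^{-1}$. Moreover, all finitely generated subgroups of $K$ are finitely presented.
\item \textup{(Linton \cite[Theorem 1.1]{Linton}.)} A finitely generated free-by-cyclic group is hyperbolic relative to finitely many ascending HNN-extensions of finite-rank free groups, and all its finitely generated subgroups are relatively quasiconvex.
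\item \textup{(Kielak--Linton \cite[Theorem 1.12 and its proof]{KL}.)} Suppose $K$ is admissible, $\cd_\Q K=3$, and $b_n(K)=0$ for $n\ge2$. Then a finite-index subgroup $L$ of $K$ is quasiconvex in an admissible group $P=N\rtimes\Z$ with $N$ finitely generated, $\cd_\Q N=2$ and $b_2(P)=0$. By construction, $P$ splits as a finite graph of groups whose vertex groups are isomorphic to finite-index subgroups of $K$ and whose edge groups are free of finite rank.
\end{enumerate}
\end{thm}

We begin by setting up the linear algebra. For a bi-ordered group $K$, let $M_K$ be the Malcev--Neumann division ring of formal series $\sum_{g\in K}a_gg$ with rational coefficients and well-ordered support. Let $D_K$ be the smallest division subring containing $\Q K$. For a ring $E\supseteq\Q K$, the homology $H_n(K;E)=\Tor_n^{\Q K}(E,\Q)$ is a left $E$-module. By \cite{Hughes,JL} (see \cite[\S2]{Fisher}), $D_K$ does not depend on the order, and
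\[
b_n(K)\ =\ \dim H_n(K;D_K)\ =\ \dim H_n(K;M_K).
\]
A thin group has cohomological dimension at most $2$ and has $b_n=0$ for $n\ge2$.

Subgroups $H\le K$ carry the induced order, so $M_H\subseteq M_K$ and $D_H\subseteq D_K$. Looking at supports shows that the sums $\bigoplus D_Hg$ and $\bigoplus gD_H$, taken over right and left cosets respectively, are direct. We need two standard consequences.

\begin{itemize}
\item[D1.] If $H$ has finite index, both sums equal $D_K$. So $H_n(H;D_H)\to H_n(K;D_K)$ is an isomorphism, by Shapiro's lemma, and $b_n(H)=[K:H]\,b_n(K)$. The same holds with $M$ in place of $D$.
\item[D2.] If $K=H\rtimes\langle t\rangle$, then $\Lambda=\bigoplus_nD_Ht^n$ is a skew Laurent polynomial ring, and so a principal ideal domain. Its Ore localization is $D_K$. Shapiro's lemma gives $H_n(H;D_H)=H_n(K;\Lambda)$, where $t$ acts on the left side by conjugation. The kernel of the map from this module to $H_n(K;D_K)$ is its $\Lambda$-torsion.
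\end{itemize}

Following Antol\'in and Jaikin-Zapirain \cite{AJ}, call $A\le K$ \emph{independent} in $K$ when $H_1(A;D_K)\to H_1(K;D_K)$ is injective. Independence is transitive, and free factors are independent by the Mayer--Vietoris sequence.

\begin{lemma}\label{index}
If $A$ is independent in $K$ and $K'\le K$ has finite index, then $A'=A\cap K'$ is independent in $K'$.
\end{lemma}

\begin{proof}
By D1, the right $\Q A$-module $D_{K'}\otimes_{\Q A'}\Q A$ is a direct summand of $D_K$. So $H_1(A';D_{K'})$ injects into $H_1(A;D_K)$, and hence into $H_1(K;D_K)$. This injection factors through $H_1(K';D_{K'})$.
\end{proof}

Our first goal is to show that finitely generated subgroups of thin groups are virtually independent. This is a form of the $L^2$-Hall property, introduced in \cite{AJ} and studied further in \cite{FM}. The next lemma rests on the acylindricity of the Feighn--Handel splitting, which is also central to \cite{Linton}.

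\begin{lemma}\label{torsion}
If $K=F\rtimes\langle t\rangle$ is thin and $F$ is free, then $H_1(F;D_F)\to H_1(K;D_K)$ is injective.
\end{lemma}

\begin{proof}
Split $K$ as in Theorem~\ref{known}(2), and put $B_j=t^jBt^{-j}$. Then $F$ is the fundamental group of a line of groups with vertex groups $B_j$. Let $F_{\le i}$ and $F_{\ge i}$ be generated by the $B_j$ with $j\le i$ and with $j\ge i$, respectively. The edge group between $B_{j-1}$ and $B_j$ is the free factor $t^jF(X)t^{-j}$ of $B_j$. So $F$ is the free product of $F_{\le i}$ and the free group on $\bigcup_{j>i}t^jYt^{-j}$. Therefore $F$ acts on a tree $T_i$ with trivial edge stabilizers whose vertex stabilizers are the conjugates of $F_{\le i}$.

We claim that any finitely generated $L\le F$ acts freely on $T_i$ for all sufficiently negative $i$. As $F(X)$ is quasiconvex, it has finite height \cite{GMRS}. So there is $h$ such that no non-trivial element fixes $h$ edges of the Bass--Serre tree of $K$. Choose $a$ with $L\le F_{\ge a}$ and take $i\le a-h$. An element of $L$ that is conjugate in $F$ into $F_{\le i}$ preserves a subtree lying over $[a,\infty)$ and a subtree lying over $(-\infty,i]$. It fixes the segment joining them, and so is trivial. This proves the claim.

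Now suppose $w\in H_1(F;D_F)$ maps to zero. By D2 it is torsion, so the elements $t^nw$, for $n\in\Z$, span a finite-dimensional $D_F$-space. They therefore all come from $H_1(F_{\le b};D_F)$ for a single $b$. Applying $t^{-n}$, we see that $w$ comes from $H_1(F_{\le i};D_F)$ for every $i$. So $w$ is killed by the connecting homomorphism
\[
\delta\colon H_1(F;D_F)\to D_F\otimes_{\Q F}C_1(T_i)
\]
of the exact sequence $0\to C_1(T_i)\to C_0(T_i)\to\Q\to0$.

On the other hand, $w$ comes from some $w'\in H_1(L;D_L)$ with $L\le F$ finitely generated, because homology commutes with directed unions. Choose $i$ so that $L$ acts freely on $T_i$. Then $\delta(w)$ is the image of $w'$ under
\[
H_1(L;D_L)\ \to\ D_L\otimes_{\Q L}C_1(T_i)\ \to\ D_F\otimes_{\Q F}C_1(T_i).
\]
The first map is injective because $C_0(T_i)$ is free over $\Q L$. The second is injective because $C_1(T_i)$ is free over $\Q F$ and $D_L\otimes_{\Q L}\Q F$ embeds in $D_F$. So $w=0$.
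\end{proof}

\begin{prop}\label{Hall}
If $K$ is thin and $A\le K$ is finitely generated, then $A\cap K'$ is independent in $K'$ for some finite-index subgroup $K'\le K$.
\end{prop}

\begin{proof}
We may assume $K=F\rtimes\langle t\rangle$ with $F$ free. Suppose first that $A\le F$. Then the two fixed points of $t$ lie in different $A$-orbits in $\partial K\smallsetminus\partial A$, on which $A$ acts freely and properly discontinuously. By ping-pong, $\langle A,t^n\rangle=A*\langle t^n\rangle$ for large $n$. By Lemma~\ref{index} and transitivity, it is enough to treat this larger subgroup. So we may assume $A\not\le F$ and then, replacing $K$ by $FA$, that $t\in A$.

By separability there are finite-index subgroups $K_1\ge K_2\ge\cdots$ with intersection $A$. Put
\[
A_0=A\cap F,\qquad F_j=K_j\cap F,\qquad D_j=D_{K_j},\qquad E_j=D_{F_j}.
\]
In the commutative square
\[
\begin{CD}
H_1(A_0;E_j)@>>>H_1(F_j;E_j)\\
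@VVV @VVV\\
H_1(A;D_j)@>>>H_1(K_j;D_j)
\end{CD}
\]
the bottom row is the Ore localization of the top row, as in D2. The right-hand map is injective by Lemma~\ref{torsion}. Let $R_j$ and $\overline R_j$ be the kernels of the top and bottom rows. Then $R_j$ is the preimage of $\overline R_j$, and its image spans $\overline R_j$.

For $k\ge j$ we have $D_j=\bigoplus gD_k$ and $E_j=\bigoplus gE_k$, where in both sums $g$ runs over coset representatives for $F_j/F_k$. The groups in the left column decompose accordingly. Since $\bigoplus g\overline R_k$ is a $D_j$-subspace of $\overline R_j$, we get $\dim_{D_k}\overline R_k\le\dim_{D_j}\overline R_j$. Fix $j$ for which this finite dimension is least. Then for all $k\ge j$ we have $\overline R_j=\bigoplus g\overline R_k$, and hence
\begin{equation}\label{stable}
R_j=\bigoplus gR_k .
\end{equation}

Let $w\in R_j$. There is a finite-rank free factor $C$ of $F$ such that $w$ comes from $H_1(L;E_j)$, where $L=A\cap C$. As an intersection of quasiconvex subgroups, $L$ is finitely generated. The finite-index subgroups $C\cap K_k$ of $C$ decrease to $L$. So for large $k$ the core graph of $L$ embeds in the covering graph corresponding to $C\cap K_k$. Then $L$ is a free factor of $C\cap K_k$, which is a free factor of $F_k$. Thus $H_1(L;E_k)$ injects into $H_1(F_k;E_k)$.

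Write $w=\sum gw_g$, with each $w_g$ coming from $H_1(L;E_k)$. By \eqref{stable} each $w_g$ dies in $H_1(F_k;E_k)$, and so is zero. Hence $R_j=0$ and $\overline R_j=0$. Take $K'=K_j$.
\end{proof}

\begin{cor}\label{survive}
If $K$ is thin and $A\le K$, then $H_1(A;D_A)\to H_1(K;D_K)$ is injective. If $A$ is finitely generated, then so is $H_1(A;M_A)\to H_1(K;M_K)$.
\end{cor}

\begin{proof}
For finitely generated $A$, take $K'$ from Proposition~\ref{Hall} and put $A'=A\cap K'$. By D1, the second map is identified with the composition of injections
\[
H_1(A';M_{A'})\to H_1(A';M_{K'})\to H_1(K';M_{K'}).
\]
The same argument applies with $D$ in place of $M$, and that case passes to directed unions.
\end{proof}

Next we deal with graphs of thin groups for which $b_2$ vanishes. In dimension two this is immediate from the results quoted above.

\begin{prop}\label{zero}
Suppose an admissible group $K$ splits as a finite graph of thin groups, and $b_2(K)=0$. Then $K$ is thin or contains a quasiconvex mapping torus.
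\end{prop}

\begin{proof}
The Mayer--Vietoris sequence gives $\cd_\Q K\le3$ and $b_n(K)=0$ for $n\ge3$.

Suppose $\cd_\Q K\le2$. By Theorem~\ref{known}(1) we may assume $K$ is free-by-cyclic. If all the peripheral subgroups in Theorem~\ref{known}(3) are cyclic, then $K$ is locally quasiconvex, and so thin. Otherwise let $J$ be a non-cyclic one. Being peripheral, it is undistorted. It is not free, so $J=F\rtimes\langle t\rangle$ with $F$ free. Its Euler characteristic is zero, so $Y=\varnothing$ in the splitting of $J$ given by Theorem~\ref{known}(2). Then $F$ is an ascending union of subgroups of bounded rank, and has finite rank by \cite{Takahasi}. As $J$ is hyperbolic and non-cyclic, $F$ is non-abelian. So $J$ is a mapping torus.

Now suppose $\cd_\Q K=3$. Take $L\le P=N\rtimes\langle t\rangle$ from Theorem~\ref{known}(4), and let $\Lambda=\bigoplus D_Nt^n$. We will show that $b_2(N)=0$, or equivalently that $H_2(P;\Lambda)=0$.

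Let $C\le P$ be thin. Since $\cd C\le2$, the module $H_2(C;\Lambda)$ is torsion-free. Its rank is $b_2(C)=0$, so it vanishes. Let $\Lambda_C\subseteq\Lambda$ be the subring generated by $D_{C\cap N}$ and $C$. It is a division ring or a skew Laurent polynomial ring, and $\Lambda$ is free over it. The finitely generated $\Lambda_C$-module
\[
H_1(C;\Lambda_C)=H_1(C\cap N;D_{C\cap N})
\]
embeds in $H_1(C;D_C)$ by Corollary~\ref{survive}. So it is torsion-free, and hence free. Therefore $H_1(C;\Lambda)$ is free.

Now let $J\le P$ have $b_2(J)=0$, and split as a finite graph of groups with thin edge groups and with $H_2(-;\Lambda)=0$ on the vertex groups. By Mayer--Vietoris, $H_2(J;\Lambda)$ embeds in a free module. It has rank zero, so it vanishes. Apply this first to the vertex groups of $P$, which are graphs of thin groups because $K$ is, and then to $P$. We get $b_2(N)=0$.

By Theorem~\ref{known}(1), $N$ is virtually free-by-cyclic. It contains no Baumslag--Solitar group, so it is hyperbolic, by Theorem~\ref{known}(3) and \cite{Mutanguha}. A torsion-free hyperbolic normal subgroup of infinite index in a hyperbolic group is a free product of closed surface groups and a free group (Rips and Sela \cite{RS}; see \cite{LMM}).

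As $\cd_\Q L=3$, the group $L\cap N$ is not free. By Kurosh's theorem it contains a finite-index subgroup of some surface free factor $S$ of $N$. There are finitely many conjugacy classes of such factors, so the normalizer of $S$ in $P$ has the form $Q=S\rtimes\langle s\rangle$. Since $L$ has finite height in $P$ and contains a finite-index subgroup of $S$, the group $L\cap Q$ has finite index in $Q$. So $L\cap Q$ is a mapping torus in $K$.

It remains to see that $Q$ is undistorted in $P$, for which we use Mitra's argument \cite{Mitra}. A nearest-point projection $\pi\colon N\to S$ is coarsely Lipschitz, and commutes with conjugation by $s$ up to bounded error. So $s^in\mapsto s^i\pi(n)$ is a coarsely Lipschitz retraction onto $Q$ of the finite-index subgroup $N\rtimes\langle s\rangle$ of $P$.
\end{proof}

We now turn to $b_2>0$. Let a bi-ordered group $K$ act cocompactly and without inversions on a tree $T$, with thin stabilizers. For each vertex or edge $x$, write $K_x$ for its stabilizer and put
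\[
M_x=M_{K_x},\qquad V_x=H_1(K_x;M_x).
\]
Each $V_x$ is a finite-dimensional $M_x$-space, and there is a map $V_e\to V_v$ whenever $v$ is an end of the edge $e$. Conjugation by $g\in K$ preserves the order, so it gives a semilinear isomorphism $V_x\to V_{gx}$. For $g\in K_x$ this is multiplication by the scalar $g$.

A \emph{subsystem} is a $K$-invariant family $U$ of subspaces $U_x\le V_x$ such that $U_e$ maps into $U_v$ whenever $v$ is an end of $e$. Its \emph{excess} is the integer
\[
\exc U\ =\ \sum_e\dim U_e-\sum_v\dim U_v,
\]
where the sums are over orbit representatives of edges and of vertices. The next result is an analogue of Friedman's theorem on the maximum excess of a sheaf on a graph \cite{Friedman}. We use series in the proof because they can be truncated.

\begin{prop}\label{minmax}
The maximum excess of a subsystem is $b_2(K)$. If $K$ is thin, then every non-zero subsystem has negative excess.
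\end{prop}

\begin{proof}
For a $K$-invariant family $W=(W_y)$ of spaces like $V$, indexed by the vertices, the edges or the half-edges of $T$, put
\[
[W]=\bigoplus_xM_K\otimes_{M_x}W_x,
\]
summing over orbit representatives. A series $m\in M_K$ splits along the cosets $gK_x$ as $\sum gm_g$ with $m_g\in M_x$. For $w\in W_x$, define the \emph{component} of $m\otimes w$ at $gx$ to be $g(m_gw)\in W_{gx}$. In terms of a basis of $W_x$, this just splits each coordinate along the cosets. So we have the following.
\begin{itemize}
\item[C1.] An element $z\in[W]$ is determined by its components $z_y$, and $(mz)_y=mz_y$ for $m\in M_y$.
\item[C2.] For an invariant family of subspaces $W'_y\le W_y$, we have $z\in[W']$ if and only if $z_y\in W'_y$ for all $y$.
\item[C3.] Replacing any set of components of $z$ by zero gives another element of $[W]$.
\end{itemize}
For C2, extend a basis of $W'_x$ to a basis of $W_x$. For C3, note that subsets of well-ordered sets are well-ordered.

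Write $U^0$ and $U^1$ for the vertex and edge parts of a subsystem $U$. Orient $T$ invariantly. As $b_2$ vanishes on the vertex groups, we have an exact sequence
\begin{equation}\label{MV}
0\to H_2(K;M_K)\to[V^1]\xrightarrow{\ \partial\ }[V^0]\to H_1(K;M_K).
\end{equation}
For any subsystem, $\partial$ maps $[U^1]$ to $[U^0]$. So $\exc U\le\dim\ker\partial=b_2(K)$.

To find a subsystem achieving equality, we describe $\partial$ locally. For a vertex $v$, let $S_v=\bigoplus M_v\otimes_{M_e}V_e$, summed over $K_v$-orbit representatives of the edges at $v$. Elements of $S_v$ have components at the edges at $v$, defined as above with $K_v$ in place of $K$. The maps $V_e\to V_v$, with signs given by the orientation, combine to give $\sigma_v\colon S_v\to V_v$. By associativity of tensor products, $[S]=[V^1]\oplus[V^1]$, with one summand for initial and one for terminal half-edges. Thus $z\in[V^1]$ restricts to an element $z|_v\in S_v$ at each vertex, and $(\partial z)_v=\sigma_v(z|_v)$.

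Define
\[
U_e=\{z_e: z\in\ker\partial\},\qquad Z_v=\{z|_v: z\in\ker\partial\}.
\]
These are subspaces by C1. Let $U_v$ be spanned by the images of the $U_e$ for $e$ at $v$, so that $U$ is a subsystem. By C2, $Z_v$ lies in $\bigoplus M_v\otimes_{M_e}U_e$. The map $\sigma_v$ sends this space onto $U_v$ and kills $Z_v$. Summing over orbit representatives of vertices gives
\begin{equation}\label{local}
\dim[Z]\ \le\ 2\dim[U^1]-\dim[U^0].
\end{equation}

Let $\Delta\colon[Z]\to[U^1]$ be the $M_K$-linear map that takes the difference of the two half-edge components at each edge. The map $z\mapsto(z|_v)_v$ embeds $\ker\partial$ in $\ker\Delta$.

We claim $\Delta$ is onto. Given an edge $e$ and $u\in U_e$, choose $z\in\ker\partial$ with $z_e=u$. Keep $z|_v$ at the vertices on one side of $e$, and replace it by zero on the other side. By C3 this is an element of $[Z]$. Its image under $\Delta$ has component $\pm u$ at $e$, and no other non-zero component. Such elements span $[U^1]$, which proves the claim. So, by \eqref{local},
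\[
b_2(K)\ \le\ \dim\ker\Delta\ =\ \dim[Z]-\dim[U^1]\ \le\ \exc U.
\]

Finally, suppose $K$ is thin and $U$ is any subsystem with $\exc U\ge0$. As $b_2(K)=0$, the map $\partial$ is injective, so $\partial\colon[U^1]\to[U^0]$ is an isomorphism. By \eqref{MV} each $U_v$ dies in $H_1(K;M_K)$. By Corollary~\ref{survive} each $U_v$ is zero, and hence $U=0$.
\end{proof}

Suppose a bi-ordered group $G$ splits as a finite graph of thin groups, with underlying graph $\Gamma_*$. Given an immersion of a finite connected graph $\Gamma\to\Gamma_*$, pull back the graph of groups to $\Gamma$. Its fundamental group is a subgroup $G_\Gamma\le G$. The next proposition is the main step of the proof.

\begin{prop}\label{descent}
Suppose that
\begin{enumerate}
\item[(i)] each edge group is independent in the vertex group at each of its ends, and
\item[(ii)] every $G_\Gamma$ with $b_2(G_\Gamma)=0$ is thin.
\end{enumerate}
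Then $b_2(G)=0$.
\end{prop}

\begin{proof}
We allow disconnected graphs $\Gamma$ immersed in $\Gamma_*$, and refer to vertices and edges as \emph{cells}. Each cell $x$ of $\Gamma$ carries a copy $V_x$ of the space attached to its image in $\Gamma_*$. A subsystem amounts to a choice of subspaces $U_x\le V_x$ that is compatible with the maps from edges to vertices. Subsystems can be lifted to covers, restricted to subgraphs, and extended by zero from subgraphs. They are closed under sum and intersection, and
\begin{equation}\label{modular}
\exc(U+U')+\exc(U\cap U')\ =\ \exc U+\exc U'.
\end{equation}

Let $b(\Gamma)$ be the sum of $b_2$ over the groups of the components of $\Gamma$. By Proposition~\ref{minmax} it is the maximum excess of a subsystem on $\Gamma$. So it does not increase on passing to a subgraph. By D1 it is multiplied by $n$ on passing to an $n$-fold cover. By (ii) and Proposition~\ref{minmax},
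\begin{equation}\label{strict}
\text{if $b(\Gamma)=0$, then the only subsystem on $\Gamma$ with $\exc\ge0$ is zero.}
\end{equation}

By (i), $\dim U_e\le\dim U_v$ whenever $v$ is an end of $e$. So the \emph{support} of $U$, the set of cells where it is non-zero, is a subgraph. It also follows that $b(\Gamma)=0$ when $\Gamma$ is a forest: root each component, and pair each edge with its end further from the root.

Suppose $b_2(G)>0$, and let $\beta$ be the least positive value of $b(\Gamma)$. Consider the pairs $(\Gamma,U)$ such that $U$ has support $\Gamma$ and $\exc U=b(\Gamma)=\beta$. Choose one for which $\sum_x\dim U_x$, summed over all cells, is least. Subject to this, let $\Gamma$ have as many cells as possible; their number is at most that sum.

Since $\Gamma$ is not a forest, some edge $f$ lies on a cycle. Form an infinite cyclic cover $\widetilde\Gamma$ from copies of $\Gamma\smallsetminus f$ indexed by $\Z$, which we call \emph{sheets}, with a lift of $f$ joining each sheet to the next. Let $\widetilde U$ be the lift of $U$. Let $\Gamma_n$ consist of sheets $1,\dots,n$ and the edges between them, and put $c_n=b(\Gamma_n)$ and $c_0=0$.

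The graph $\Gamma_n$ embeds in an $n$-fold cover of $\Gamma$, and carries the restriction of $\widetilde U$. So
\[
n\beta-\dim U_f\ \le\ c_n\ \le\ n\beta .
\]
Also $\Gamma_{n+1}$ contains two copies of $\Gamma_n$ that meet in a copy of $\Gamma_{n-1}$. Applying \eqref{modular} to subsystems of maximum excess on these gives $c_{n+1}+c_{n-1}\ge2c_n$. The increments $c_{n+1}-c_n$ are therefore non-decreasing, and as $c_n\le n\beta$ they are all at most $\beta$. Now fix the least $n$ with $c_n>0$. By the minimality of $\beta$,
\begin{equation}\label{steps}
c_{n-1}=0,\qquad c_n=\beta,\qquad c_{n+k}\le(k+1)\beta\quad\text{for }k\ge0.
\end{equation}

Let $W$ be a subsystem on $\Gamma_n$ with excess $\beta$. We may assume $W\subseteq\widetilde U$. Indeed, on the $n$-fold cover containing $\Gamma_n$ the lift of $U$ has maximum excess, so by \eqref{modular} intersecting with it does not lower the excess of $W$.

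Let $W^{(k)}$ be the translate of $W$ by $k$ sheets, and let $\Sigma_k=W^{(0)}+\dots+W^{(k)}$. We show by induction that this sum is direct and that $\exc\Sigma_k=(k+1)\beta$. For $k=0$ this is clear. For $k\ge1$, the subsystem $\Sigma_k$ is supported in $\Gamma_{n+k}$, so \eqref{modular} and \eqref{steps} give
\[
\exc\bigl(\Sigma_{k-1}\cap W^{(k)}\bigr)\ =\ k\beta+\beta-\exc\Sigma_k\ \ge\ 0 .
\]
This intersection is supported in the copy of $\Gamma_{n-1}$ on sheets $k+1,\dots,k+n-1$. Since $c_{n-1}=0$, it is zero by \eqref{strict}. This completes the induction.

So the translates of $W$ form a direct sum inside $\widetilde U$. Consequently, for every cell $x$ of $\Gamma$,
\begin{equation}\label{count}
\sum_{\tilde x}\dim W_{\tilde x}\ \le\ \dim U_x,
\end{equation}
where $\tilde x$ runs over the lifts of $x$.

Let $\Gamma'\subseteq\Gamma_n$ be the support of $W$. Then $(\Gamma',W)$ is one of the pairs we considered. Our first extremal choice forces equality in \eqref{count} for every $x$, so $\Gamma'\to\Gamma$ is onto. Our second then forces $\Gamma'\to\Gamma$ to be an isomorphism. Thus $\widetilde\Gamma\to\Gamma$ has a section. This is impossible, because a cycle that crosses $f$ once does not lift to a closed path.
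\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The fiber of a mapping torus has infinite height, so it is not quasiconvex \cite{GMRS}. Hence (a) and (b) cannot both hold.

Suppose (b) fails. By Agol's theorem \cite{Agol} we may pass to a finite-index subgroup and assume that $G=\pi_1X$ for a compact special cube complex $X$. We prove that $G$ is thin, by induction on the number of edges of $X$. If there are no edges, then $G$ is trivial.

Otherwise, remove the open cubical neighborhood of a hyperplane. This splits $G$ as a graph of groups with a quasiconvex edge group. The vertex groups are the fundamental groups of locally convex subcomplexes of $X$, which are special and have fewer edges. They are quasiconvex in $G$, so they contain no quasiconvex mapping torus. By induction they are thin, and so the edge group is thin too.

Apply Proposition~\ref{Hall} to both inclusions of the edge group in a vertex group. The resulting finite-index subgroups of the vertex groups are quasiconvex, and so separable, in $G$. So there is a finite-index normal subgroup $G'$ of $G$ whose intersections with the vertex groups lie in these subgroups. By Lemma~\ref{index} and normality, the induced splitting of $G'$ satisfies Proposition~\ref{descent}(i).

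An immersion of a finite connected graph $\Gamma$ into the underlying graph of this splitting extends to a finite covering. So $G'_\Gamma$ is a vertex group in a splitting of a finite-index subgroup of $G$ over quasiconvex subgroups. It is therefore quasiconvex in $G$ \cite[\S6]{KM}. In particular it is admissible and contains no quasiconvex mapping torus. If $b_2(G'_\Gamma)=0$, then it is thin by Proposition~\ref{zero}. This is condition (ii) of Proposition~\ref{descent}.

So $b_2(G')=0$. By Proposition~\ref{zero} once more, $G'$ is thin, and hence so is $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{equivalent}]
Quasiconvex subgroups have finite height and injective Cannon--Thurston maps, so (i) implies the other conditions. If (i) fails, then Theorem~\ref{main} gives a quasiconvex mapping torus, and its fiber $N$ violates (ii) and (iii). It also violates (iv): its limit set is the whole boundary of the mapping torus, which is not homeomorphic to $\partial N$.
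\end{proof}

\begin{proof}[Proof of Corollary~\ref{random}]
If $G$ has no quasiconvex mapping torus, then it has a thin subgroup $K$ of finite index. This has dimension at most $2$, and its finitely generated subgroups are finitely presented. If $G$ is non-elementary, then $K$ contains $F_2$, so $b_1(K)>0$ by Corollary~\ref{survive}. Thus $\chi(K)=-b_1(K)<0$.

With probability tending to $1$, the random groups in question are non-elementary hyperbolic and have aspherical presentations. They are cubulated, by \cite{OW} at density less than $1/6$ and by \cite{Wise} for a fixed number of relators. With $m\ge k-1$ relators the Euler characteristic is $1-k+m\ge0$. So they contain quasiconvex mapping tori, and as they have dimension $2$, the fibers are free.
\end{proof}

\section{Remarks}

\begin{remark}
Both kinds of fiber are needed in Theorem~\ref{main}. A group of dimension $2$ contains no mapping torus of a closed surface. The fundamental group of a closed hyperbolic $3$-manifold contains no mapping torus of a free group, since its free subgroups of finite rank are all quasiconvex.
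\end{remark}

\begin{remark}
The proof gives no bound on the rank of the fiber, and in generic groups that rank must be large. Fix $k$, $m$ and $r$ with $m\ge k\ge2$. With probability tending to $1$, every $r$-generated subgroup of infinite index in a random group with $k$ generators and $m$ relators is free \cite{Arzhantseva}. A mapping torus in such a group has infinite index, since its Euler characteristic is zero. So the ranks of the fibers in Corollary~\ref{random} tend to infinity with the length of the relators.
\end{remark}

\begin{remark}
Theorem~\ref{main} concerns the ambient group. It finds a mapping torus in every quasiconvex subgroup that contains a given distorted subgroup $H$, but it does not place the fiber inside $H$. So it does not answer Swarup's question for an individual subgroup.

We also have not determined which cubulated hyperbolic groups contain a hyperbolic subgroup with no Cannon--Thurston map. By Theorem~\ref{main} any such group contains a mapping torus. Does every cubulated hyperbolic group with $b_2>0$ contain an example like that of \cite{BR}?
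\end{remark}

\end{document}
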